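# Symplectic circle actions with exactly two fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a symplectic circle action with exactly two fixed points on a closed symplectic 6-manifold, answering a question of Jang and Tolman. The previous minimum for a non-Hamiltonian action was ten. Every system of weights allowed by localization occurs. Chen's orbifold adjunction formula, applied to the reduced spaces, shows why the earlier constructions stop at ten. It also gives integrality and parity conditions on a two-point action, and we build the examples from data satisfying these conditions. In dimension $2n$ the construction gives actions with $(n-1)!$ fixed points. The case $n=4$ answers a question of Godinho, Pelayo and Sabatini.

## 1. Introduction

### Previous results

A Hamiltonian circle action on a closed symplectic $2n$-manifold has at least $n+1$ fixed points. A symplectic circle action with a fixed point on a closed connected manifold is Hamiltonian in the Kähler case [Fr] and in dimension four [Mc].

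McDuff [Mc] found a non-Hamiltonian action in dimension six with fixed tori. Tolman [T] found the first one with isolated fixed points; it has 32. The best previous result I know is that of Jang and Tolman [JT], who obtain $2k$ fixed points in dimension six for every $k\ge5$. In both constructions the weights are $\pm(1,1,-2)$.

For circle actions on closed connected almost complex manifolds of positive dimension, the following restrictions are known.

* There cannot be exactly one fixed point.
* Two fixed points occur only in dimensions 2 and 6. In dimension 6 the weights are $(a,b,-a-b)$ and $(-a,-b,a+b)$ with $a,b>0$. This is due to Kosniowski; see [PT, J1].
* Three fixed points occur only in dimension 4 [J1].
* In dimension 10, an action with a fixed point has at least six [J2].

The almost complex sphere $S^6$ has actions with two fixed points. Jang and Tolman [JT, §1] ask:

> Is there a (necessarily non-Hamiltonian) symplectic circle action on a closed 6-dimensional symplectic manifold with exactly 2 fixed points?

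Godinho, Pelayo and Sabatini [GPS, §1] ask whether there is a compact almost complex $S^1$-manifold of dimension 8 with $c_1c_3=0$ and exactly six fixed points. I know of no earlier answer to either question.

### New results

An *isotropy sphere* is a component of $M^{\mathbb Z_m}$, $m\ge2$, that is a 2-sphere. Call an action with isolated fixed points *pure* if it is free outside the fixed points and the isotropy spheres. Effective linear almost complex actions on $S^6$ with two fixed points are pure.

**Theorem A.** *Let $k\ge1$, and let $(a_1,b_1),\dots,(a_k,b_k)$ be pairs of coprime positive integers. There is a closed connected symplectic 6-manifold $M$, with $\pi_1(M)\cong\mathbb Z$, carrying a pure non-Hamiltonian symplectic circle action with exactly $2k$ fixed points. Their weights are $\pm(a_l,b_l,-a_l-b_l)$, $1\le l\le k$.*

The case $k=1$ answers the question of Jang and Tolman, with all possible weights of an effective action.

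The *period group* of an action on $(M,\Omega)$ with generating vector field $\xi$ is the group of periods of $\iota_\xi\Omega$. When it equals $\mathbb Z$, there is a map $\mu:M\to\mathbb R/\mathbb Z$ with $d\mu=-\iota_\xi\Omega$.

**Theorem B.** *Let $w_1,w_2,w_3$ be nonzero, pairwise coprime integers with sum zero, ordered so that $w_3$ is even. Consider pure actions on closed connected symplectic 6-manifolds that have period group $\mathbb Z$ and exactly two fixed points, of weights $\pm(w_1,w_2,w_3)$. When $|w_i|\ge2$, let $S_i$ be the isotropy sphere with stabilizer $\mathbb Z_{|w_i|}$.*

1. *For every such action, the two fixed points lie on the same level of $\mu$, each $S_i$ has integer area, and $S_3$ has even area.*
2. *Conversely, let $\alpha_1,\alpha_2,\alpha_3$ be positive integers with $\alpha_3$ even and*
$$\gcd(\alpha_1w_1-\alpha_3w_3,\ \alpha_2w_2-\alpha_3w_3)=1.\tag{1}$$
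*Then there is such an action in which each $S_i$ has area $\alpha_i$.*

If some $w_i=\pm1$, then $\alpha_i$ is a free parameter and can be chosen to satisfy (1). In that case the conditions on the areas in part 1 are necessary and sufficient. I do not know whether (1) can be dropped in general.

**Theorem C.** *Let $n\ge4$ and $k\ge1$. Let $v_1,\dots,v_n$ be distinct integers whose differences have greatest common divisor 1. There is a closed connected symplectic $2n$-manifold with a symplectic circle action having exactly $k\,(n-1)!$ fixed points. For each cyclic ordering $\sigma$ of $\{1,\dots,n\}$, it has $k$ fixed points with weights*
$$v_{\sigma(2)}-v_{\sigma(1)},\ \dots,\ v_{\sigma(n)}-v_{\sigma(n-1)},\ v_{\sigma(1)}-v_{\sigma(n)}.\tag{2}$$
*The action extends to an effective symplectic $T^{n-2}$-action in which no nontrivial one-parameter subgroup is Hamiltonian.*

The rank $n-2$ is optimal, since an effective symplectic $T^{n-1}$-action with a fixed point is Hamiltonian (a theorem of Kim; see [HK]).

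**Corollary D.** *Consider circle actions with finite nonempty fixed set on closed connected symplectic manifolds.*

1. *In dimensions $6,8,10,12$, the least possible number of fixed points is $2,4,6,4$ respectively. Each minimum is attained by a non-Hamiltonian action.*
2. *In dimensions $2n=6,8,10,12,14,18$, the possible numbers of fixed points when $c_1c_{n-1}=0$ are exactly the positive multiples of $2,6,24,4,12,8$ respectively.*

The case $2n=8$ of part 2 answers the question of [GPS], with a symplectic example.

### Method and credit

Chen [C] closes up a local model by symplectic cutting, and obtains constraints from the fractional contributions of orbifold points to the adjunction formula. Section 2 applies this formula to the Euler class of the reduced spaces. This proves Theorem B(1), and shows that the bound $k\ge5$ of [JT] is sharp for actions of their type. It also tells us what to build: a pure two-point action has no smooth reduced space, and its isotropy spheres must wrap around the moment circle.

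Sections 3–6 construct such actions and are logically independent of Section 2. We cap off a flat symplectic torus bundle using Lerman's cuts [L]. The caps are symplectic versions of Mumford's degenerations of abelian varieties [Mu]. The parity condition found by adjunction reappears as the condition under which the monodromy can be cancelled without adding isotropy.

Torus fibrations with one hexagonal Mumford fibre also appear in recent work on complex structures on $S^6$ [A, V]. No result of that work is used here.

**Conventions.** We take $S^1=\mathbb R/\mathbb Z$ and $\iota_{X_f}\Omega=-df$. A sublattice is *primitive* if the quotient by it is torsion-free. For a quadratic form we write $Q(y)=Q(y,y)$.

## 2. Orbifold adjunction in the reduced spaces

Let $C$ be an embedded pseudoholomorphic suborbifold of an almost complex 4-orbifold $X$, with underlying genus $g$ and cone points of orders $m_i$. Chen's formula [C, Theorem 3.1] reads
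$$C\cdot C-c_1(TX)\cdot C=2g-2+\sum_i(1-1/m_i).$$
Modulo 2, it needs holomorphicity only near the cone points.

**Lemma 2.1.** *Let $X$ be a closed almost complex 4-orbifold with isolated singular points. Let $C$ be a closed oriented 2-dimensional suborbifold. Suppose that near each singular point it contains, $C$ is a coordinate axis in a standard complex chart $\mathbb C^2/\mathbb Z_{m_i}$, with the complex orientation. Then*
$$C\cdot C-c_1(TX)\cdot C\equiv\sum_i(1-1/m_i)\pmod{2\mathbb Z}.$$

*Proof.* By [C, Lemma 3.6], the Chern number of a complex orbifold bundle over $C$ is a relative Chern number on the complement of discs about the cone points, plus local terms. The local terms and the boundary trivialization are determined by equivariant trivializations over the discs.

Apply this to $TX|_C$ and to $TC\oplus\nu_C$, where $\nu_C$ is the normal bundle. These are isomorphic as oriented real bundles, by an isomorphism that is complex linear over the discs. So their local terms agree, and their relative Chern numbers reduce modulo 2 to the same relative second Stiefel–Whitney number. Finally,
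$$c_1(TC\oplus\nu_C)\cdot C=\chi(|C|)-\sum_i(1-1/m_i)+C\cdot C,$$
and $\chi(|C|)$ is even. ∎

Now let $M^6$ carry a pure action with period group $\mathbb Z$, and suppose the weights at each fixed point sum to zero. They are then pairwise coprime.

Along an isotropy sphere $S$ with stabilizer $\mathbb Z_m$, the normal $\mathbb Z_m$-representation has weights $(j,-j)$, with $j$ prime to $m$. A real lift of $\mu|_S$ increases from one pole to the other by $m\cdot\operatorname{area}(S)$.

For a regular value $t$, the quotient $X_t=\mu^{-1}(t)/S^1$ is a symplectic 4-orbifold. Its singular points are the orbits in which the isotropy spheres meet $\mu^{-1}(t)$. Let $L_t$ be the orbifold line bundle associated with $\mu^{-1}(t)\to X_t$, and put $e_t=c_1(L_t)$.

The next lemma is of Duistermaat–Heckman type.

**Lemma 2.2.**

1. *The number $e_t^2$ is locally constant on the regular values. At a critical value it jumps by $\epsilon\sum_p 1/(w_1w_2w_3)(p)$. Here $p$ runs over the fixed points on that level, and $\epsilon$ is a universal sign.*
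2. $\int_0^1e_t^2\,dt=0$.
3. $c_1(TX_t)\cdot e_t=0$.

*Proof.* Away from the fixed points, choose an invariant 1-form $\eta$ with $\eta(\xi)=1$ that is dilation invariant in linear charts at the fixed points. The form $d\eta$ is basic and represents $\pm e_t$.

Basic 6-forms vanish, so $\eta\wedge(d\eta)^2$ is closed. Up to fixed orientation conventions, its integral over $\mu^{-1}(t)$ is $e_t^2$, and its integral over a small sphere about a fixed point is the Bott residue $1/(w_1w_2w_3)$. Stokes' theorem gives part 1.

Since the weights sum to zero, $\det_{\mathbb C}TM$ has an invariant unit section near each fixed point. Choose an invariant unitary connection $\nabla$ making these sections parallel. Then $\nabla_\xi-\mathcal L_\xi$ is multiplication by an invariant function $\varphi$ that vanishes near the fixed points.

The Chern form $\rho$ of $\nabla-\varphi\eta$ is basic and vanishes near the fixed points. It represents $c_1(TX_t)$, because $TM|_{\mu^{-1}(t)}$ is equivariantly the pullback of $TX_t$ plus a trivial line. The form $\eta\wedge d\eta\wedge\rho$ is smooth and closed on all of $M$. Hence $c_1(TX_t)\cdot e_t$ is independent of $t$.

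Let $\beta$ be $d\eta$ or $\rho$. Every 6-form $\gamma$ equals $\eta\wedge\iota_\xi\gamma$, so
$$d(\Omega\wedge\eta\wedge\beta)=\Omega\wedge d\eta\wedge\beta=d\mu\wedge\eta\wedge d\eta\wedge\beta .$$
Integrate over the complement of balls of radius $\delta$ about the fixed points. The boundary terms are $O(\delta^2)$. Letting $\delta\to0$ shows that $e_t^2$ and $c_1(TX_t)\cdot e_t$ both have mean zero. This gives parts 2 and 3. ∎

**Proof of Theorem B(1).** Put $m_i=|w_i|$ and $P=m_1m_2m_3$. The isotropy groups act trivially on the fibres of $L_t^P$. A generic section of $L_t^P$ therefore vanishes along a closed surface in the smooth locus, so $Pe_t^2\in\mathbb Z$.

Suppose the fixed points lie on different levels. By Lemma 2.2(1), $e_t^2$ takes exactly two values, and these are consecutive multiples of $1/P$. Such a function cannot have mean zero. So the fixed points lie on one level, and $e_t^2=0$ for all regular $t$.

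For $m_i\ge2$, let $\alpha_i$ be the area of $S_i$. Then $n_i=m_i\alpha_i$ is an integer, and $X_t$ has exactly $n_i$ singular points of order $m_i$.

The $m_i$ are pairwise coprime. By the Chinese remainder theorem, there is an integer $\kappa$ such that at every singular point the isotropy group acts on $L_t^\kappa$ as it does on the first coordinate $z_1$ of a suitable chart. Thus $z_1$ is a local section of $L_t^\kappa$.

Extend these local sections to a global section transverse to zero, and let $C$ be its zero set. Then $C\cdot C=\kappa^2e_t^2=0$ and $c_1(TX_t)\cdot C=0$. Lemma 2.1 gives
$$\sum_{m_i\ge2} n_i(1-1/m_i)\in2\mathbb Z .$$
Pairwise coprimality forces $m_i\mid n_i$, that is, $\alpha_i\in\mathbb Z$. Then $\sum\alpha_i(m_i-1)$ is even. Only $m_3$ is even, so $\alpha_3$ is even. ∎

The same argument locates the limit of the earlier constructions, which contain a free level set.

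**Proposition 2.3.** *Suppose an action on a closed connected symplectic 6-manifold has period group $\mathbb Z$ and $2k>0$ fixed points, all of weights $\pm(1,1,-2)$. If it is free on some level $\mu^{-1}(t_0)$, then $k\ge5$.*

*Proof.* A component of $M^{\mathbb Z_m}$ without fixed points would submerse onto $\mathbb R/\mathbb Z$ and meet the free level. So the action is pure.

There are $k$ isotropy spheres, and all of them miss the level $t_0$. Let $n(t)$ be the number that meet level $t$. Lemma 2.2 gives $e_t^2=e_{t_0}^2+\epsilon\, n(t)/2$, and hence
$$0<|e_{t_0}^2|=\tfrac12\int_0^1n(t)\,dt<k/2 .$$
Since $X_{t_0}$ is smooth, Lemmas 2.1 and 2.2(3) show that $e_{t_0}^2$ is an even integer. Hence $k>4$. ∎

## 3. Capping off torus bundles

Let $H$ be a lattice with a nondegenerate integer-valued alternating form $\omega$, not necessarily unimodular. Then $F=H_{\mathbb R}/H$ is a symplectic torus.

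Let $A=1+\nu\in Sp(H,\omega)$ with $\nu\neq0$ and $\nu^2=0$. Put $K=\ker\nu\subset H$. Since $A^{-1}=1-\nu$, the bilinear form $\omega(z,\nu z')$ is symmetric, and its radical is $K_{\mathbb R}$. Put $q(z)=\omega(z,\nu z)$.

Call $A$ *admissible* if the following hold.

* **(A1)** $\nu(H)$ is primitive in $H$.
* **(A2)** $q$ is positive definite on $H_{\mathbb R}/K_{\mathbb R}$.
* **(A3)** If $h_0,\dots,h_p$ are the points of $H/K$ that are $q$-nearest to some point of $H_{\mathbb R}/K_{\mathbb R}$, then $h_1-h_0,\dots,h_p-h_0$ are part of a basis of $H/K$.

### Symplectic cutting

We use the multiple form of Lerman's cut [L]. Let $(f_h)$ be Poisson commuting functions on a symplectic manifold $E$, each generating a circle action. Assume the sets $\{f_h\le0\}$ form a locally finite family. Put
$$E_+=\{f_h\ge0\text{ for all }h\},\qquad I(x)=\{h:f_h(x)=0\}.$$
Suppose the torus $T^{I(x)}$ acts freely at $x$, for every $x\in E_+$. Collapsing these orbits then turns $E_+$ into a symplectic manifold $E_{\rm cut}$.

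The construction is local. For a finite set $I$, the part of $E_{\rm cut}$ coming from the open set $U_I=\{f_h>0\text{ for all }h\notin I\}$ is the symplectic reduction
$$\{(x,\zeta)\in U_I\times\mathbb C^I:\ f_h(x)=\pi|\zeta_h|^2\text{ for }h\in I\}/T^I .$$
Symplectomorphisms of $E$ that permute the $f_h$ descend to $E_{\rm cut}$.

### The cap of an admissible $A$

Define
$$E=\big(\mathbb R\times\mathbb R\times H_{\mathbb R}/K\big)\big/\big((r,\theta,z)\sim(r,\theta+1,Az)\big),\qquad\Omega=dr\wedge d\theta+\omega .$$
For $h\in H/K$, put
$$f_h=r+\tfrac12q(z-h).$$
This is well defined on $E$, since $Az-z\in K_{\mathbb R}$. Its Hamiltonian vector field and flow are
$$X_{f_h}=\partial_\theta+\nu(z-h),\qquad(r,\theta,z)\mapsto(r,\ \theta+t,\ z+t\nu(z-h)).\tag{3}$$
The flow has period 1, because $\nu h\in K$. It preserves $r$ and the class $\bar z\in H_{\mathbb R}/K_{\mathbb R}$, so the $f_h$ Poisson commute. Local finiteness follows from (A2).

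For $x=(r,\theta,z)\in E_+$, the set $I(x)$ is either empty or the set $\{h_0,\dots,h_p\}$ of lattice points nearest to $\bar z$. In the second case, let $b\in K_{\mathbb R}$. By (3), the element $(t_0,\dots,t_p)$ sends $x$ to $(r,\theta,z+b)$ if and only if
$$\sum_{i\ge0} t_i\in\mathbb Z\quad\text{and}\quad b+\sum_{i\ge1}t_i\,\nu(h_i-h_0)\in K.\tag{4}$$
By (A1) and (A3), the vectors $\nu(h_i-h_0)$ are part of a basis of $H$. So for $b=0$, condition (4) forces all $t_i\in\mathbb Z$. Thus $T^{I(x)}$ acts freely at $x$, and $E_{\rm cut}$ is a manifold.

The group $H/K$ acts symplectically on $E$ by translating $z$, and it permutes the $f_h$. Its action on $E_{\rm cut}$ is free and properly discontinuous, because this is already true of its action on $\bar z$. Define the *cap*
$$W_A=E_{\rm cut}/(H/K).$$

The subset $\{r\le1\}$ of $W_A$ is compact, since the distance from $\bar z$ to the lattice is bounded. The subset $\{r>0\}$ is untouched by the cut. It is the flat $F$-bundle with monodromy $A$ over $(0,\infty)\times S^1$, with form $dr\wedge d\theta+\omega$.

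The torus $K_{\mathbb R}/K$ acts symplectically on $W_A$ by translating $z$. For a primitive vector $v\in K$, call $\mathbb Rv/\mathbb Zv$ the *$v$-circle*. It acts freely where $I(x)$ is empty. Elsewhere, (4) shows that its stabilizer at $[x]$ is
$$\{t\in\mathbb R/\mathbb Z:\ tv\in K+\operatorname{span}_{\mathbb R}(\nu(h_1-h_0),\dots,\nu(h_p-h_0))\}.\tag{5}$$
In particular, $[x]$ is fixed exactly when $v$ lies in that span.

### Closing up

Let $V\subset H$ be a nonzero primitive sublattice. Let $\Gamma_V\subset Sp(H,\omega)$ be its pointwise stabilizer.

**Proposition 3.1.** *Let $A_i=1+\nu_i\in\Gamma_V$, $1\le i\le s$, be admissible. Suppose $A_1\cdots A_s$ is a product of $g$ commutators in $\Gamma_V$. Then there is a closed connected symplectic manifold $M$ of dimension $\operatorname{rk}H+2$, with a symplectic action of $V_{\mathbb R}/V$, such that:*

1. *$M$ is the union of the sets $\{r\le1\}\subset W_{A_i}$ and an $F$-bundle on which the action is free;*
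2. *no nontrivial one-parameter subgroup is Hamiltonian;*
3. *if $g=0$, the inclusion of a fibre induces a surjection $H/\sum_i\nu_i(H)\to\pi_1(M)$.*

*Proof.* Let $\Sigma$ be a compact oriented surface of genus $g$ with $s$ boundary circles. Give it an area form that equals $dr\wedge d\theta$ on collars $[1,1+\varepsilon)\times S^1$.

The hypothesis gives a flat $F$-bundle over $\Sigma$ with structure group $\Gamma_V$ and boundary monodromies $A_i$. The sum of $\omega$ and the area form is symplectic on its total space. Fibrewise translation by $V_{\mathbb R}/V$ is well defined, free and symplectic.

Over the $i$-th collar, these data agree exactly with those on $\{1\le r<1+\varepsilon\}\subset W_{A_i}$. Gluing gives $M$ and part 1. For $0\ne b\in V_{\mathbb R}$, the form $\iota_b\Omega$ restricts on a fibre to a nonzero constant 1-form. This gives part 2.

Now let $g=0$. A loop in $W_{A_i}$ can be pushed off the cut locus, which has codimension two, and then into $r\ge1$. So $\pi_1(M)$ is generated by $H$ and the boundary circles of the zero section.

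Each $f_h$ generates a circle action on the connected manifold $E_{\rm cut}$, with a fixed point at $r=0$, $z=h$. Its orbits are therefore null-homotopic. At $r=1$, $z=0$, the orbit of $f_0$ is the boundary circle of the zero section. The orbit of $f_h$ through the same point differs from it by the fibre class $-\nu_ih$. This gives part 3. ∎

### Twists

For $\delta\in H$, put $\tau_\delta(z)=z+\omega(z,\delta)\delta$. If $\delta$ is primitive and $\omega(H,\delta)=d\mathbb Z$ with $d>0$, define the *twist*
$$T_\delta(z)=z+d^{-1}\omega(z,\delta)\,\delta .$$
Thus $\tau_\delta=T_\delta^{\,d}$.

Twists are admissible: here $\nu(H)=\mathbb Z\delta$, $q(z)=\omega(z,\delta)^2/d$ and $H/K\cong\mathbb Z$. Formula (5) gives the following.

**Lemma 3.2.** *Let $v,\delta$ be primitive with $\omega(v,\delta)=0$. If $v\ne\pm\delta$, the $v$-circle has no fixed point in $W_{T_\delta}$. If $v,\delta$ are part of a basis of $H$, it acts freely.* ∎

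## 4. The cap containing the fixed points

Let $n\ge3$ and $N=\mathbb Z^n/\mathbb Z(1,\dots,1)$. Let $\varepsilon_i\in N$ be the images of the unit vectors. Choose positive integers $\alpha_{ij}=\alpha_{ji}$ and put
$$Q(y)=\sum_{i<j}\alpha_{ij}(y_i-y_j)^2 .$$
This form is positive definite on $N_{\mathbb R}$. Define
$$H=N\oplus N,\qquad\omega((x,y),(x',y'))=Q(y,x')-Q(x,y'),\qquad A(x,y)=(x+y,y).\tag{6}$$
Then $A\in Sp(H,\omega)$, $K=\nu(H)=N\oplus0$ and $q(x,y)=Q(y)$. So (A1) and (A2) hold. When a vector of $N$ is regarded as a vector of $H$, it is placed in $N\oplus0$.

For a permutation $\sigma$, put
$$h^\sigma_p=\varepsilon_{\sigma(1)}+\dots+\varepsilon_{\sigma(p)},\qquad\Delta_\sigma=\{h_0^\sigma=0,\ h_1^\sigma,\dots,h_{n-1}^\sigma\}.$$
The vectors $h_1^\sigma,\dots,h^\sigma_{n-1}$ form a basis of $N$. The translates of $\Delta_\sigma$ that contain $0$ correspond to the cyclic rotations of $\sigma$. So translation classes of the $\Delta_\sigma$ correspond to cyclic orderings.

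The next lemma goes back to Voronoi. It implies (A3).

**Lemma 4.1.** *The set of points of $N$ nearest to any $y\in N_{\mathbb R}$ is contained in a translate of some $\Delta_\sigma$. Each $\Delta_\sigma$ is the set of nearest points for exactly one $y$.*

*Proof.* Let $h,h'$ both be nearest to $y$. Represent $h'-h$ by an integer vector with least coordinate $0$. Write this vector as $s+s'$, where $s$ is the indicator vector of its support. Then $(s_i-s_j)(s'_i-s'_j)\ge0$ for all $i,j$.

If some coordinate of the vector is at least 2, one of these products is positive, so $Q(s,s')>0$. This contradicts minimality, because
$$Q(h+s-y)+Q(h+s'-y)=Q(h-y)+Q(h'-y)-2Q(s,s').$$
So every difference of nearest points is represented by a $0$–$1$ vector.

Translate one nearest point to $0$. The others are then indicator vectors of subsets. These subsets are nested, since otherwise some difference would have both $1$ and $-1$ as coordinates. This proves the first assertion.

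For the second, consider
$$h\mapsto\sum_{i<j}\alpha_{\sigma(i)\sigma(j)}\,(h_{\sigma(i)}-h_{\sigma(j)})(h_{\sigma(i)}-h_{\sigma(j)}-1).$$
This function is nonnegative on $N$ and vanishes on $\Delta_\sigma$. It equals $Q(h-y)$ plus a constant, for some $y$. By the first assertion, the nearest set of this $y$ is exactly $\Delta_\sigma$. The point $y$ is unique because it is equidistant from an affine basis. ∎

**Proposition 4.2.** *Let $v=(v_1,\dots,v_n)\in N$ be primitive with distinct coordinates. The $v$-circle has exactly one fixed point in $W_A$ for each cyclic ordering $\sigma$, and no others. The weights at that point are given by (2).*

*Proof.* The differences of a proper subset of $\Delta_\sigma$ lie in a hyperplane $\{y_i=y_j\}$, and this hyperplane does not contain $v$. By (5), a point is therefore fixed exactly when its set $I$ is a translate of some $\Delta_\sigma$.

The condition $I=\Delta_\sigma$ determines $y$ and $r$. The remaining coordinates $(\theta,x)$ form an $n$-torus, on which the $n$-torus $T^I$ acts freely and hence transitively. So this locus collapses to a single point.

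In the cutting chart at that point, the tangent space is $\mathbb C^I$, and $f_{h_p^\sigma}$ rotates the $p$-th coordinate with weight 1. Put
$$t_p=v_{\sigma(p+1)}-v_{\sigma(p)}\quad(1\le p\le n-1),\qquad t_0=v_{\sigma(1)}-v_{\sigma(n)}.$$
Then $\sum t_p=0$ and $-\sum t_ph_p^\sigma=v$ in $N$. By (3), $\sum t_pX_{f_{h_p^\sigma}}=v$. So the weights are the $t_p$. ∎

Now let $n=3$. Put
$$\ell_1=y_2-y_3,\qquad\ell_2=y_3-y_1,\qquad\ell_3=y_1-y_2,$$
and write $Q=\sum\alpha_i\ell_i^2$. The map $(\ell_1,\ell_2,\ell_3)$ identifies $N$ with the integer triples of sum zero, and $\ker\ell_i=\mathbb Z\varepsilon_i$. Given $w_1,w_2,w_3$ as in Theorem B, let $v\in N$ be the primitive vector with $\ell_i(v)=w_i$.

**Proposition 4.3.** *The $v$-circle has exactly two fixed points in $W_A$, with weights $\pm(w_1,w_2,w_3)$. They are joined by three invariant spheres. The $i$-th sphere has generic stabilizer $\mathbb Z_{|w_i|}$ and area $\alpha_i$. The action is free outside these spheres.*

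*Proof.* The first statement is Proposition 4.2. By (5), the action is free where $|I|\le1$.

If $|I|=2$, then $I$ is a translate of $\{0,\varepsilon_i\}$ for a unique $i$. The stabilizer is then
$$\{t:tv\in N+\mathbb R\varepsilon_i\}=\{t:tw_i\in\mathbb Z\}=\mathbb Z_{|w_i|}.$$

Let $\{i,j,l\}=\{1,2,3\}$. The pair $\{0,\varepsilon_i\}$ lies in exactly two translated triangles $\Delta_\sigma$, one for each cyclic ordering. Their third vertices are $h=-\varepsilon_j$ and $h'=-\varepsilon_l$.

The locus $f_0=f_{\varepsilon_i}=0$ in $E_{\rm cut}$ lies over the segment joining the two corresponding points $y$. Over each interior point of the segment it is one free orbit of $f_h$, and over each endpoint it is a point. So it is a sphere joining the fixed points. Since $h+h'=\varepsilon_i$,
$$f_h+f_{h'}-f_0-f_{\varepsilon_i}=-Q(h,h')=\alpha_i .$$
Thus $f_h$ has range $[0,\alpha_i]$ on the sphere, and the area of the sphere is $\alpha_i$. ∎

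## 5. Dimension six

It remains to cancel the monodromy $A$ using caps on which the action is free.

Let $(H,\omega)$ have rank 4, and let $D$ be the absolute value of its Pfaffian. Suppose $u,v\in H$ satisfy $\omega(u,v)=1$. Then there is an $\omega$-orthogonal splitting
$$H=\langle u,v\rangle\oplus\Lambda,\qquad\Lambda=\langle\lambda_1,\lambda_2\rangle,\qquad\omega(\lambda_1,\lambda_2)=D.\tag{7}$$
In particular, $Sp(H,\omega)$ acts transitively on the vectors $v$ with $\omega(H,v)=\mathbb Z$.

Let $\Gamma$ be the stabilizer of $v$. Call $T_\delta$ a *free twist* if $\delta\in v^\perp$ has primitive image in $v^\perp/\mathbb Zv\cong\Lambda$. By Lemma 3.2, the $v$-circle acts freely on the cap of a free twist. Let $G\subset\Gamma$ be the monoid generated by the free twists, with no inverses allowed.

**Lemma 5.1.** *The monoid $G$ is a subgroup of $\Gamma$ of index at most 2. It equals $\Gamma$ if $D$ is even. It contains $\tau_{m\lambda+jv}$ whenever $\lambda\in\Lambda$ is primitive, $m$ is odd and $j\in\mathbb Z$.*

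*Proof.* The twists $T_{\lambda_1},T_{\lambda_2}$ fix $u$ and $v$. They act on $\Lambda$ by
$$\begin{pmatrix}1&-1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
They generate $SL(\Lambda)$ and satisfy $(T_{\lambda_1}T_{\lambda_2})^6=1$. So their inverses are positive words in them, and $G\supset SL(\Lambda)$. Since $G$ is invariant under conjugation by $\Gamma$, it contains the normal closure $G_0$ of $SL(\Lambda)$.

For $\lambda\in\Lambda$, put
$$E_\lambda(z)=z+\omega(z,v)\lambda+\omega(z,\lambda)v .$$
Direct calculation shows that $E_\lambda\in\Gamma$, that $gE_\lambda g^{-1}=E_{g\lambda}$ for $g\in SL(\Lambda)$, and that
$$E_\lambda E_{\lambda'}=E_{\lambda+\lambda'}\,\tau_v^{\,\omega(\lambda',\lambda)},\tag{8}$$
$$\tau_{m\lambda+jv}=\tau_\lambda^{\,m^2}E_\lambda^{\,mj}\,\tau_v^{\,j^2}.\tag{9}$$

Any $g\in\Gamma$ sends $u$ to some $u+\lambda+jv=\tau_v^jE_\lambda u$. An element fixing both $u$ and $v$ lies in $SL(\Lambda)$. Hence $\Gamma$ is generated by $SL(\Lambda)$, the central element $\tau_v$, and the $E_\lambda$ with $\lambda$ primitive.

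All $E_\lambda$ with $\lambda$ primitive have the same image $x$ in $\Gamma/G_0$. Let $t$ be the image of $\tau_v$. The quotient is abelian, and we write it additively.

From $E_{-\lambda}=E_\lambda^{-1}$ we get $2x=0$. From (8) applied to $\lambda_1,\lambda_2$ we get $x=-Dt$. So $\Gamma/G_0$ is generated by $t$, and $2Dt=0$. A submonoid of a finite group is a subgroup, so $G$ is a normal subgroup of $\Gamma$.

By (9), for primitive $\lambda$ the class of $\tau_{m\lambda+jv}$ in $\Gamma/G$ is $(j^2+mjD)t$. Now $\tau_{\lambda+v}$ is a free twist, so $(1+D)t=0$ in $\Gamma/G$. Together with $2Dt=0$, this gives $2t=0$.

If $D$ is even, it follows that $t=0$. If $D$ and $m$ are odd, then $j^2+mjD$ is even. This proves all the assertions. ∎

**Lemma 5.2.** *Take the data (6) with $n=3$ and $\ell_i(v)=w_i$. If (1) holds and $\alpha_3$ is even, then $\omega(H,v)=\mathbb Z$ and $A\in G$.*

*Proof.* We have
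$$\omega((x,y),v)=Q(y,v)=(\alpha_1w_1-\alpha_3w_3)\,\ell_1(y)+(\alpha_2w_2-\alpha_3w_3)\,\ell_2(y).$$
So (1) says that $\omega(H,v)=\mathbb Z$. Clearly $A\in\Gamma$.

In the coordinates $(\ell_1,\ell_2)$, we have $\varepsilon_1=(0,-1)$, $\varepsilon_2=(1,0)$ and $\varepsilon_3=(-1,1)$. Therefore
$$Q=\begin{pmatrix}\alpha_1+\alpha_3&\alpha_3\\ \alpha_3&\alpha_2+\alpha_3\end{pmatrix},\qquad\sum_i\alpha_i\,\varepsilon_i\varepsilon_i^{\mathsf T}=\operatorname{adj}Q,\qquad D=\det Q .$$
It follows that $\sum_i\alpha_iQ(y,\varepsilon_i)\varepsilon_i=Dy$, that is,
$$A^D=\tau_{\varepsilon_1}^{\alpha_1}\,\tau_{\varepsilon_2}^{\alpha_2}\,\tau_{\varepsilon_3}^{\alpha_3}.$$

If $D$ is even, then $A\in\Gamma=G$. Suppose $D$ is odd. The image of $\varepsilon_i$ in $v^\perp/\mathbb Zv$ is $|\det(v,\varepsilon_i)|=|w_i|$ times a primitive vector. Since $w_1,w_2$ are odd, Lemma 5.1 gives $\tau_{\varepsilon_1},\tau_{\varepsilon_2}\in G$. Since $\alpha_3$ is even, $\tau_{\varepsilon_3}^{\alpha_3}\in G$. So $A^D\in G$. As $D$ is odd and $G$ has index at most 2, we conclude that $A\in G$. ∎

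**Proof of Theorems A and B(2).** For Theorem B(2), put $k=1$ and use the given $w_i$ and $\alpha_i$.

For Theorem A, order each triple $(a_l,b_l,-a_l-b_l)$ as $(w_1^l,w_2^l,w_3^l)$, with $w_3^l$ even. The integers $R_l=w_1^l-2w_3^l$ are odd. Take
$$\alpha_1=1,\qquad\alpha_2=\prod_l|R_l|,\qquad\alpha_3=2 .$$
Condition (1) then holds for every $l$, because
$$\gcd(R_l,\ \alpha_2w_2^l-2w_3^l)=\gcd(R_l,2w_3^l)=\gcd(w_1^l,2w_3^l)=1 .$$

In both cases, let $(H,\omega,A)$ be given by (6). Let $v^l\in N$ correspond to the $l$-th triple, and put $v=v^1$.

By (7), there are $g_l\in Sp(H,\omega)$ with $g_lv^l=v$. Put $A_l=g_lAg_l^{-1}$. The cap $W_{A_l}$ with its $v$-circle is isomorphic to $W_A$ with its $v^l$-circle. By Lemma 5.2, each $A_l$ lies in the group $G$ associated with $v$.

Since $G$ is a group and is generated by free twists as a monoid, there are free twists with
$$A_1\cdots A_k\,T_{\delta_1}\cdots T_{\delta_s}=1 .$$
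By appending $(T_{\lambda_1}T_{\lambda_2})^6$, we may assume that $\lambda_1$ and $\lambda_2$ occur among the $\delta_j$.

Apply Proposition 3.1 with $V=\mathbb Zv$ and $g=0$. We obtain a closed connected symplectic 6-manifold $M$ with a non-Hamiltonian circle action. By Lemma 3.2, the action is free outside the caps $W_{A_l}$. By Proposition 4.3, it is pure and has the required fixed points, weights and areas.

By Proposition 3.1(3), $\pi_1(M)$ is a quotient of $H/\langle v,\lambda_1,\lambda_2\rangle=\mathbb Zu$. The closed form $\iota_v\Omega$ has period $-1$ on $u$. So $\pi_1(M)\cong\mathbb Z$, and the period group is $\mathbb Z$. ∎

For example, $w=(1,1,-2)$ and $(\alpha_1,\alpha_2,\alpha_3)=(1,2,2)$ give an action with two fixed points that is free outside a single sphere. That sphere wraps four times around the moment circle, which is the least number allowed by Theorem B(1).

## 6. Higher dimensions

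**Lemma 6.1.** *Let $V\subset H$ be a primitive isotropic sublattice. Consider the classes $[T_\delta]$ in the abelianization $\Gamma_V^{\rm ab}$, for primitive $\delta\in V^\perp\setminus V$. The monoid they generate is a group.*

*Proof.* Fix such a $\delta$. The radical of $\omega$ on $V^\perp$ is $V$, so there is $\delta'\in V^\perp$ with $\omega(\delta,\delta')\neq0$.

Let $\Pi$ be the rational plane spanned by $\delta,\delta'$, and put $\Pi_{\mathbb Z}=\Pi\cap H$. Then $H_{\mathbb Q}=\Pi\oplus\Pi^\perp$ and $V\subset\Pi^\perp$. Let $SL(\Pi_{\mathbb Z})\cong SL_2(\mathbb Z)$ act on $H_{\mathbb Q}$, trivially on $\Pi^\perp$.

Choose $m\ge1$ such that the projection of $H$ to $\Pi$ lies in $\frac1m\Pi_{\mathbb Z}$. Then the principal congruence subgroup $\Gamma(m)\subset SL(\Pi_{\mathbb Z})$ preserves $H$. So $\Gamma(m)\subset\Gamma_V$. Also $\tau_\delta^m\in\Gamma(m)$.

Since $\Gamma(m)$ is normal of finite index, the transfer homomorphism $SL_2(\mathbb Z)^{\rm ab}\to\Gamma(m)^{\rm ab}$ sends $[\tau_\delta^m]$ to $\sum_g[g\tau_\delta^mg^{-1}]$. Here $g$ runs over a set of coset representatives, which we take to include $1$. As $SL_2(\mathbb Z)^{\rm ab}\cong\mathbb Z/12$, we obtain
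$$12m\sum_g[\tau_{g\delta}]=0\quad\text{in }\Gamma_V^{\rm ab}.$$

Each $g\delta$ is a primitive vector in $V^\perp\setminus V$, and each $\tau_{g\delta}$ is a positive power of $T_{g\delta}$. So this is a relation with positive coefficients in which $[T_\delta]$ occurs. Hence $-[T_\delta]$ lies in the monoid. ∎

**Proof of Theorem C.** Use (6) with all $\alpha_{ij}=1$, and let $v=(v_1,\dots,v_n)\in N$. This vector is primitive.

Since $n\ge4$, each of the vectors $\varepsilon_1$ and $\varepsilon_1-\varepsilon_j$ ($j\ge2$) has two equal coordinates. So none of them is parallel to $v$. Choose a rational hyperplane in $N_{\mathbb Q}$ that contains $v$ and none of these vectors. Let $V\subset N\oplus0$ be its set of lattice points.

Then $V$ is primitive and isotropic, of rank $n-2$. The vectors $\varepsilon_1$ and $\varepsilon_1-\varepsilon_j$ are primitive and lie in $V^\perp\setminus V$.

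We have $Q(y,\varepsilon_1)=ny_1-\sum_iy_i$ and $Q(y,\varepsilon_1-\varepsilon_j)=n(y_1-y_j)$. Therefore
$$T_{\varepsilon_1}(x,y)=\Big(x+\big(ny_1-\textstyle\sum_iy_i\big)\varepsilon_1,\ y\Big),\qquad T_{\varepsilon_1-\varepsilon_j}(x,y)=\big(x+(y_1-y_j)(\varepsilon_1-\varepsilon_j),\ y\big).$$
Since $\sum_j\varepsilon_j=0$ in $N$,
$$\sum_{j\ge2}(y_1-y_j)(\varepsilon_1-\varepsilon_j)=\Big(ny_1-\sum_iy_i\Big)\varepsilon_1+y .$$
This says that $A\,T_{\varepsilon_1}=\prod_{j\ge2}T_{\varepsilon_1-\varepsilon_j}$.

So $[A]$ lies in the group of Lemma 6.1, and hence so does $-k[A]$. Thus there are primitive $\delta_1,\dots,\delta_s\in V^\perp\setminus V$ such that $A^kT_{\delta_1}\cdots T_{\delta_s}$ is a product of commutators in $\Gamma_V$.

Apply Proposition 3.1 to $k$ copies of $A$ and these twists. The torus $V_{\mathbb R}/V\cong T^{n-2}$ acts effectively, and no nontrivial one-parameter subgroup is Hamiltonian. By Lemma 3.2, the $v$-circle has no fixed points in the caps of the twists. Proposition 4.2 describes its fixed points in the $k$ copies of $W_A$. ∎

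**Proof of Corollary D.** Let $M_k$ be a manifold from Theorem A with $2k$ fixed points.

For part 1, use diagonal actions on
$$M_1,\qquad M_1\times\mathbb{CP}^1,\qquad M_1\times\mathbb{CP}^2,\qquad M_1\times M_1,$$
with generic linear actions on the projective spaces. These are non-Hamiltonian and have $2,4,6,4$ fixed points. The matching lower bounds were recalled in Section 1.

For part 2, the divisibility theorem of [GPS] applies to almost complex circle actions with finite nonempty fixed set and $c_1c_{n-1}=0$. It states that the number of fixed points is divisible by $12/\gcd(m,12)$ if $n=2m$, and by $24/\gcd(m-1,12)$ if $n=2m+1$. This gives necessity.

In Theorems A and C the weights at each fixed point sum to zero, and products keep this property. By the Atiyah–Bott localization formula, every Chern number containing a factor $c_1$ then vanishes.

Theorem C gives an 8-manifold $Y_k$ with $6k$ fixed points, and a 10-manifold with $24k$. Dimensions $6,12,14,18$ are covered by $M_k$, $M_k\times M_1$, $Y_k\times M_1$ and $M_k\times M_1\times M_1$. ∎
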